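\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}
\newcommand{\C}{\mathbb C}\newcommand{\K}{\mathbb K}\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}\newcommand{\one}{\mathbf 1}\newcommand{\bt}{\mathbf t}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\DL}{\langle\!\langle}\newcommand{\DR}{\rangle\!\rangle}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Aut}{Aut}

\title{\bf Quasi-Modularity in the Gromov--Witten Theory of\\ Calabi--Yau Orbifolds of Arbitrary Dimension}
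\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Gromov--Witten classes of finite quotients of Calabi--Yau complete intersections in Fano orbifolds are quasi-modular, in all genera and with all insertions. The dimension is arbitrary, the group may be non-abelian and need not preserve the volume form, and no semisimplicity is assumed. The classes converge on a common domain, lie in one finitely generated differential ring, and satisfy a modular transformation law and anomaly equations. In dimension one the law gives the weight formula of Shen and Zhou. An example in dimension two shows that classical quasi-modular forms no longer suffice.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the generating series of the Gromov--Witten (GW) invariants of a Calabi--Yau (CY) target are, in every genus, quasi-modular forms for the monodromy group of its quantum connection \cite{BCOV,ABK}.

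The prediction is well understood in dimension one, where the targets are the quotients $\X_r=[E/\mathbb Z_r]$, $r=1,2,3,4,6$, of elliptic curves. Milanov and Ruan \cite{MR} treated $r=3,4,6$. Shen and Zhou \cite[Theorem 1.3]{SZ} proved for all five targets that an ancestor correlation function of genus $g$, with $T$ twisted insertions and $D$ divisor insertions, is a quasi-modular form of weight $T+2D+2g-2$ for $\Gamma(r)$. Versions with values in $H^*(\Mb_{g,n})$ are proved in \cite{MRS,OP}.

Much less is known for compact orbifolds of higher dimension. Iritani, Milanov, Ruan and Shen \cite{IMRS} proved modularity for the quotient of a Fermat hypersurface by its maximal diagonal symmetry group. That choice of group makes the theory generically semisimple. For the quintic threefold itself, finite generation and anomaly equations were obtained in \cite{CGL,GJR}. See \cite{OW} for conjectures on Enriques and bielliptic surfaces, and \cite{ST} for the B-model.

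Each $\X_r$ is the quotient of a plane cubic by a finite linear group. In this paper we replace the cubic by a CY complete intersection of any dimension, the plane by a Fano orbifold, and $\mathbb Z_r$ by any finite group.

\subsection{Gromov--Witten classes of Calabi--Yau orbifolds}

An \emph{orbifold} is a connected smooth Deligne--Mumford stack over $\C$ with projective coarse space and trivial generic stabilizer. It is CY if $c_1=0$ in rational cohomology, and \emph{Fano} if the anticanonical class of the stack is ample. We write $N^1$ for the space of divisor classes.

Let $\X$ be a CY orbifold of dimension $\delta\ge1$. Let $H$ be its full Chen--Ruan cohomology, with pairing $\eta$ and unit $\one$. All degrees are half the usual ones. Let $\mathfrak t_{\rm tw}\subset H$ be spanned by the fundamental classes of the sectors of age one. For $\tau=\tau'+\tau''\in\mathfrak t:=N^1(\X)_\C\oplus\mathfrak t_{\rm tw}$ and $2g-2+n>0$, the \emph{GW class} is
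\begin{equation}\label{class}
\Omega_{g,n}(\tau)(\phi_1,\dots,\phi_n)=\sum_{\beta,k}\frac{e^{\tau'\cdot\beta}}{k!}\,
{\rm st}_*\Big(\prod_{i\le n}{\rm ev}_i^*\phi_i\prod_{i>n}{\rm ev}_i^*\tau''\cap[\Mb_{g,n+k}(\X,\beta)]^{\rm vir}\Big).
\end{equation}
Here ${\rm st}$ is the forgetful map to $\Mb_{g,n}$, and virtual classes are normalized as in \cite{Ts}. The class \eqref{class} has degree $\delta(g-1)+\sum\deg\phi_i$. Setting $\tau''=0$ and $q^\beta=e^{\tau'\cdot\beta}$ gives the \emph{$q$-series} of $\X$. Their integrals against $\psi$-classes are the ancestor correlation functions $\DL\cdots\DR_{g,n}$ of \cite{SZ}.

A \emph{chart} of dimension $\rho$ is a substitution
\[
\tau(y)=\sum_{a=1}^\rho\ell_a\log y_a+t(y),\qquad t(y)\in\mathfrak t[[y_1,\dots,y_\rho]].
\]
We require that the $\ell_a$ be linearly independent ample classes, integral on curve classes, and that $t(0)\in N^1(\X)_\C$. The chart is \emph{standard} if $\rho=\dim N^1(\X)$ and $t(y)$ has no twisted part. A standard chart is just an invertible change of variables $q_a=y_ae^{t_a(y)}$ in the $q$-series. We put $\theta_a=y_a\partial/\partial y_a$.

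\subsection{Quasi-modularity in higher dimensions}

The theorem of Shen and Zhou does not extend word for word.

\begin{prop}\label{sextic}
Let $\X$ be the quotient of a double plane branched along a smooth sextic by the covering involution. Let $h$ be the class of a line and $\Delta$ the fundamental class of the twisted sector. With the Eisenstein series $E_4(q),E_6(q)$ and the modular invariant $j(q)$,
\[
\DL h,\Delta,\Delta\DR_{0,3}=\frac{3E_4^2}{E_6\cdot{}_2F_1\big(\frac13,\frac23;1;\frac{1728}{j}\big)^2}=3+648q+\cdots .
\]
This function has no meromorphic continuation to $|q|<1$.
\end{prop}

One must therefore use the periods of the whole quantum connection. Let $z$ have degree one. An even operator $b(z)$ is \emph{unitary} if $b(-z)^*b(z)=1$. Let $\mathsf B$ be the linear algebraic group of unitary elements of $\End(H)[z]$ that are homogeneous of degree zero. It has a character $\chi$ defined by $b\one=\chi(b)\one$. It acts on systems of classes by Givental's graph sum $\Omega\mapsto b^\bullet\Omega$, recalled in Section \ref{action}. The following definition is modelled on \cite{BCOV,YY,AMSY,CI}.

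\begin{dfn}\label{qm}
The GW theory of $\X$ is \emph{quasi-modular on the chart} $\tau(y)$ if there are a finitely generated algebra $\OO\subset\C[[y]]$ of algebraic power series and an element $U\in\mathsf B(\C[[y]])$, with $U|_{y=0}=1$, such that:
\begin{itemize}
\item[(a)] $U^{-1}\circ\big(z\theta_a+(\theta_a\tau)\star\big)\circ U=z\theta_a+A_a$ with $A_a\in\End(H)\otimes\OO[z]$, where $\star$ is the quantum product;
\item[(b)] for all $g,n$, the classes $\Omega^{\rm alg}_{g,n}:=\chi(U)^{2-2g-n}\,(U^\bullet\Omega(\tau(y)))_{g,n}$ have coefficients in $\OO$.
\end{itemize}
If the chart is standard, we say that \emph{the $q$-series of $\X$ are quasi-modular}.
\end{dfn}

The elements of $\OO$ play the role of modular functions. The entries of $U$ play the roles of a modular form of weight one and of $E_2$. The definition has the expected consequences.

\begin{thm}\label{conseq}
Suppose that the GW theory of $\X$ is quasi-modular on a chart. After enlarging $\OO$, the following hold with $S=\operatorname{Spec}\OO[y_1^{-1},\dots,y_\rho^{-1}]$.
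\begin{enumerate}
\item \emph{Convergence.} The series $t(y)$ and all $\Omega_{g,n}$ converge on one neighbourhood of $y=0$.
\item \emph{Finite generation.} All $\Omega_{g,n}$ have coefficients in the ring $\mathcal R$ generated over $\OO$ by the entries of $U$. It is closed under the $\theta_a$ and, for a standard chart, under the $q_a\partial/\partial q_a$.
\item \emph{Modularity.} The classes continue meromorphically to the universal cover of $S$. For $\gamma\in\pi_1(S)$,
\begin{equation}\label{law}
\Omega_{g,n}(\gamma s)=\chi(J_\gamma)^{2g-2+n}\,\big((J_\gamma^{-1})^\bullet\Omega(s)\big)_{g,n}.
\end{equation}
The automorphy factor $J_\gamma(s)\in\mathsf B$ is determined by genus zero data through \eqref{factor}.
\item \emph{Anomaly equations.} The classes lift to regular functions on $S\times\mathsf B$ that satisfy \eqref{hae}.
\end{enumerate}
\end{thm}

\subsection{Fano master spaces and modularity in all genera}

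From now on $V$ is an orbifold with trivial canonical bundle, $G$ is a finite group acting faithfully on it, and $\X=[V/G]$. Our main result is the following.

\begin{thm}\label{main}
Suppose that the action of $G$ extends to a Fano orbifold $Z\supset V$, and that one of the following holds.
\begin{itemize}
\item[(i)] $V$ is the complete intersection of sections $f_j\in H^0(Z,\LL^{d_j})$, $d_j>0$, where $\LL$ is $G$-invariant, $-K_Z\equiv(\sum d_j)\LL$, and the $f_j$ of each degree span a $G$-invariant linear system.
\item[(ii)] $V$ is the intersection of $G$-invariant smooth divisors with normal crossings.
\item[(iii)] The blow-up of $Z$ along $V$ is Fano.
\end{itemize}
Then the GW theory of $\X$ is quasi-modular on a chart whose dimension is at least the rank of $N^1(Z)^G\to N^1(V)^G$. If this map is onto and $V$ has no sector of age one (for instance, if $V$ is a manifold), then the $q$-series of $\X$ are quasi-modular.
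\end{thm}

\begin{cor}\label{list}
The $q$-series of the following orbifolds are quasi-modular.
\begin{enumerate}
\item $[V/G]$, where the manifold $V$ has dimension $\ne2$ and is either a CY complete intersection in a weighted projective space or an anticanonical divisor in a Fano orbifold. Here $G$ is any finite group of ambient automorphisms that preserves $V$ and acts faithfully on it. In dimension two the same holds if the invariant divisor classes are ambient.
\item Every CY root stack of a Fano manifold along a smooth divisor.
\item The Borcea--Voisin orbifolds $[(\Sigma\times E)/\mathbb Z_2]$, where the K3 surface $\Sigma$ is a double cover of a del Pezzo surface.
\end{enumerate}
\end{cor}

Both statements follow from a general criterion. Let $\T=\C^*$.

\begin{dfn}
A \emph{Fano master space} for $(V,G)$ is a Fano orbifold $\Y$ with a $\T$-action such that:
\begin{itemize}
\item $\X$ is a connected component of the fixed locus;
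\item the \'etale $G$-cover $V\to\X$ extends over $\Y$;
\item some equivariant divisor class $p$ has weight zero on $\X$ and positive weight on all other fixed components.
\end{itemize}
\end{dfn}

\begin{thm}\label{criterion}
If $(V,G)$ has a Fano master space $\Y$, then the GW theory of $\X$ is quasi-modular on a chart of dimension equal to the rank of $N^1(\Y)\to N^1(\X)$. If $V$ has no sector of age one, the chart has no twisted part.
\end{thm}

The equivariant GW classes of $\Y$ are polynomials in the Novikov variables. Localization shows that they contain a deformation of the theory of $\X$ as a summand, and the theory of $\X$ is the part of lowest degree. The main step is to prove that the filtration by degree is algebraic. We recover it from the logarithm of a shift operator, which also accounts for the fractional ages.

Several ideas come from earlier work. Fan and Lee \cite{FL} realized a hypersurface as a fixed locus in a blow-up. Chang, Guo and Li \cite{CGL} derived the polynomial structure of the quintic from a degree bound in a master theory. Orbifold Fano hosts for derived categories appear in \cite{KL}. The summation of localization graphs follows Givental \cite{Giv,CGT},\ and shift operators are used to decompose quantum connections in \cite{Ir2}.

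\subsection{Future directions}

We do not prove the prediction for every CY orbifold, since we do not know which ones have master spaces. If $V$ has sectors of age one, our chart may have a twisted part. We also do not determine $S$ or its monodromy. In dimension one we thus recover the transformation law and the weights of \cite{SZ}, but not the level or the absence of poles.

\subsection*{Outline of the paper}
Section 2 proves Theorem \ref{conseq} and Proposition \ref{sextic}. Section 3 constructs master spaces, which reduces Theorem \ref{main} and Corollary \ref{list} to Theorem \ref{criterion}. Section 4 contains the localization formulas, and Section 5 proves Theorem \ref{criterion}.

\section{Quasi-modular forms and Ramanujan identities}

\subsection{Graph sums and algebraic series}\label{action}

Let $W$ be a super vector space with a non-degenerate pairing $\eta$. Let $\omega_{g,n}:W^{\otimes n}\to H^*(\Mb_{g,n})$ be a symmetric system of classes. For a unitary $R(z)\in\End(W)[[z]]$ put
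\[
\mathsf e_R(z,z')=\frac{\eta^{-1}-(R(-z)\otimes R(-z'))\eta^{-1}}{z+z'},\qquad
(R^\bullet\omega)_{g,n}=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\prod_v\omega_{g_v,n_v}.
\]
The sum is over stable graphs, with gluing maps $\xi_\Gamma$. The $i$-th leg carries $R(-\psi_i)\phi_i$ and each edge carries $\mathsf e_R(\psi,\psi')$. This is Givental's action without translation \cite[Section 2]{PPZ}. It satisfies
\begin{equation}\label{compose}
(R_1R_2)^\bullet=R_2^\bullet R_1^\bullet,
\end{equation}
and it is compatible with orthogonal direct sums.

Algebraic power series form the Henselization of the polynomial ring at the origin. Hence the implicit function theorem holds for them, and any finite set of them lies in the coordinate ring of a connected affine \'etale neighbourhood of the origin. We may thus always enlarge $\OO$ to such a ring. It is then closed under partial derivatives, and we may also invert any given unit.

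\subsection{Proof of Theorem \ref{conseq}}

Let $\mathsf M(\tau,z)$ be the usual fundamental solution of $\X$, built from two-point descendants. It is unitary and homogeneous of degree zero, and $\mathsf M-1$ strictly raises degrees in $H$. Moreover
\[
z\partial_v\mathsf M=\mathsf M\circ(v\star),\qquad \mathsf M\one=\one+\tau/z+O(z^{-2}).
\]
By Definition \ref{qm}(a), the period matrix $\Phi=\mathsf MU$ satisfies
\begin{equation}\label{pf}
z\theta_a\Phi=\Phi A_a .
\end{equation}
At $z=1$ the operator $U$ does not raise degrees. So $\Phi=\mathsf MU$ is a block triangular factorization, and $\mathsf M$, $U$, $\tau$ are rational functions of $\Phi$.

(1) Set $z=1$ and write $\Phi=\prod y_a^{\ell_a}\cdot\Psi$. Then $\Psi$ is a power series with $\theta_a\Psi=\Psi A_a-\ell_a\Psi$. Summing over $a$ gives a Fuchsian equation in the radial direction with convergent coefficients, so $\Psi$ converges. Its triangular factors, and hence $t$ and $U$, converge as well. By \eqref{compose},
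\begin{equation}\label{invert}
\Omega_{g,n}=\chi(U)^{2g-2+n}\big((U^{-1})^\bullet\Omega^{\rm alg}\big)_{g,n}.
\end{equation}
The right side is a finite sum. It converges wherever $U$ and the generators of $\OO$ do.

(2) The first claim follows from \eqref{invert} and $U^{-1}=U(-z)^*$. Condition (a) reads
\begin{equation}\label{ram}
z\theta_aU=UA_a-\big(UA_aU^{-1}\big)\big|_{z=0}\,U .
\end{equation}
These are the \emph{Ramanujan identities} for $\mathcal R$, and they show that $\theta_a\mathcal R\subset\mathcal R$.

Put $v_a=A_a|_{z=0}\one=\chi(U)U^{-1}|_{z=0}(\theta_a\tau)$. These vectors lie in $H\otimes\OO$ and equal $\ell_a$ at $y=0$. After inverting a unit, there are $\OO$-linear forms $v^a$ dual to them. On a standard chart, the derivative along $\ell\in N^1(\X)$ is then $\sum_a\chi(U)\,v^a(U^{-1}|_{z=0}\ell)\,\theta_a$, which preserves $\mathcal R$.

(3) The system \eqref{pf} is regular on $S$. So $\Phi$ continues to the universal cover, and $\Phi(\gamma s)=g_\gamma\Phi(s)$ with $g_\gamma$ constant. Then $\mathsf M$, $U$ and, by \eqref{invert}, $\Omega$ continue meromorphically. The element $J_\gamma(s)=U(\gamma s)U(s)^{-1}$ is determined by the triangular factorization
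\begin{equation}\label{factor}
g_\gamma\,\mathsf M(s)=\mathsf M(\gamma s)\,J_\gamma(s).
\end{equation}
Since $\Omega^{\rm alg}$ is single-valued, \eqref{law} follows from \eqref{invert} and \eqref{compose}.

(4) Put $\mathsf F_{g,n}(s,b)=\chi(b)^{2g-2+n}((b^{-1})^\bullet\Omega^{\rm alg}(s))_{g,n}$. This is regular on $S\times\mathsf B$, and it equals $\Omega_{g,n}$ at $b=U(s)$. For $r\in\operatorname{Lie}\mathsf B$, differentiate along $b\mapsto e^{\epsilon r}b$ and use \eqref{compose}:
\begin{equation}\label{hae}
\begin{split}
\partial_r\mathsf F_{g,n}(\phi)={}&(2g-2+n)\,d\chi(r)\,\mathsf F_{g,n}(\phi)-\sum_i\mathsf F_{g,n}(\dots,r(-\psi_i)\phi_i,\dots)\\
&+\sum_{\Gamma}\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big(\prod_v\mathsf F_{g_v,n_v}\Big)\Big(\phi,\frac{(r(-\psi)\otimes1+1\otimes r(-\psi'))\eta^{-1}}{\psi+\psi'}\Big).
\end{split}
\end{equation}
Here $\Gamma$ runs over the stable graphs with one edge. \qed

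\subsection{Dimension one}

For $\X_r$, let $P$ be the point class. Then $\mathsf M=e^{\tau P/z}$ on the span of $\one,P$, and $\mathsf M=1$ on the classes of fractional degree. Suppose $g_\gamma$ sends $\tau$ to $(a\tau+b)/(c\tau+d)$. Then \eqref{factor} gives
\[
\chi(J_\gamma)=c\tau+d,\qquad J_\gamma^{-1}\one=(c\tau+d)^{-1}\one,\qquad J_\gamma^{-1}P=(c\tau+d)P-cz\one,
\]
and $J_\gamma$ is constant on the twisted sectors. So \eqref{law} is the law of a vector-valued quasi-modular form of weight
\[
(2g-2+n)-(n-T-D)+D=T+2D+2g-2 .
\]
For example, let $\mu$ be the superdimension of $H$. The function $f=\DL P\DR_{1,1}$ transforms to $(c\tau+d)^2f+c(c\tau+d)(\frac\mu{24}-\frac12)$. The constant $\frac\mu{24}-\frac12$ was found case by case in \cite[Section 4.1]{SZ}.

\subsection{Dimension two: proof of Proposition \ref{sextic}}

The orbifold is the square root stack of $\PP^2$ along the sextic. By the extended mirror theorem for root stacks \cite{FTY}, its $J$-function is obtained, modulo $x^2$, by normalizing and changing variables in
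\[
z\,y^{h/z}\sum_{k\ge0}y^k\frac{\prod_{b=1}^{6k}(6h+bz)}{\prod_{b=1}^k(h+bz)^3}
\left(\frac{\one}{\prod_{b=1}^{3k}(3h+bz)}+\frac{x\,\Delta}{z\prod_{b=1}^{3k}(3h+(b-\frac12)z)}\right).
\]
The untwisted part gives the classical mirror map $y=1/j(q)$ \cite{LY}. Hence $d\log y/d\log q=E_6/E_4$ and $1-1728y=E_6^2/E_4^3$.

The coefficient of $x$ is
\[
y^{h/z}\sum_k(64y)^k\frac{\prod_{b=1}^{3k}(3h+bz)}{\prod_{b=1}^k(h+bz)^3}\,\Delta=\varpi\cdot(1+\sigma h/z)\Delta .
\]
Here $\varpi={}_2F_1(\frac13,\frac23;1;1728y)$, and $\varpi\sigma$ is a logarithmic solution of the same hypergeometric equation. The Wronskian gives $d\sigma/d\log y=(1-1728y)^{-1}\varpi^{-2}$. The quantum differential equation gives $h\star\Delta=(d\sigma/d\log q)\,h\Delta$. Since $\eta(h\Delta,\Delta)=3$, the formula follows.

As $q$ increases to $e^{-2\pi}$, the function $E_6$ acquires a simple zero and $\varpi$ diverges logarithmically. So the correlator is not meromorphic there. \qed

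As a check, $648$ is twice the number of bitangents of a general sextic.

\section{Construction of Fano master spaces}

We use stack-theoretic weighted blow-ups along smooth centres \cite{ATW}. They are smooth. If the weights add up to $s$, the exceptional divisor $E$ has discrepancy $s-1$, and $-E$ is relatively ample.

\begin{prop}\label{blow}
Let $\Z=[Z/G]$ be Fano. Suppose that some weighted blow-up $\widetilde\Z$ of $\Z$ along $\X$ is Fano. Then $(V,G)$ has a Fano master space $\Y$ with a map $\Y\to\Z$ extending the inclusion of $\X$.
\end{prop}

\begin{proof}
Let the local equations $f_j$ of $\X$ have weights $s_j$, and put $s=\sum s_j$. Let $\T$ act diagonally on $\PP^s$ with distinct weights. Let $o$ be the fixed point at which the hyperplane class $h$ has the smallest weight, normalized to be zero. Let $\{x=0\}$ be a coordinate hyperplane through $o$.

Let $\Y_0$ be the blow-up of $\Z\times\PP^s$ along $\X\times\{x=0\}$, with weights $s_j$ on the $f_j$ and $1$ on $x$. The strict transform of $\Z\times\{x=0\}$ is a smooth divisor $D\cong\widetilde\Z\times\PP^{s-1}$ of class $h-E$. Let $\Y$ be the $m$-th root stack of $\Y_0$ along $D$. Then
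\[
-K_\Y=(-K_\Z+h)+(s-1+\tfrac1m)D,\qquad
-K_\Y|_D=(-K_{\widetilde\Z}-\tfrac1mE)+(s+\tfrac1m)h .
\]
The second class is ample for large $m$. Since $D$ is relatively ample, the first is an ample class plus a positive multiple of $D$. Testing on curves inside and outside $D$, we see that $-K_\Y$ stays nef after a small ample class is subtracted. So $\Y$ is Fano.

Over a neighbourhood of $o$, the complement of $D$ is given by equations $f_j=x^{s_j}u_j$, and $x$ and the $u_j$ have non-zero $\T$-weights. Its fixed locus is $\{x=u_j=0\}=\X$. The only other fixed component over $o$ lies in $D$, and the normal bundle of $D$ has non-zero weight there. So $p=Nh\pm D$ has the required weights, for large $N$ and the right sign. The $G$-cover is pulled back from $\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{criterion}]
It suffices to find a master space that maps to $\Z$. Case (iii) is Proposition \ref{blow}.

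In case (i), give $f_j$ the weight $d_j$. This weighting is $G$-invariant. On the weighted blow-up, the $f_j$ induce sections of multiples of $\LL-E$ without common zero, so $\LL-E$ is nef. If $s=1$, then $\widetilde\Z=\Z$. If $s>1$, then $-K_{\widetilde\Z}=\LL+(s-1)(\LL-E)$ is ample, because $\LL-\epsilon E$ is ample for small $\epsilon>0$. So Proposition \ref{blow} applies.

In case (ii), let $B_i\subset\Z$ be the divisors, and let $\Y_i$ be the blow-up of $\Z\times\PP^1$ along $B_i\times\{0\}$. This is a conic bundle with two disjoint $\T$-fixed sections $D_i^\pm$. The class $-K_{\Y_i/\Z}=D_i^++D_i^-$ is relatively ample. The complement of the sections has the local equation $u_iv_i=f_i$. By the normal crossings hypothesis, the fibre product of the $\Y_i$ over $\Z$ is smooth.

Let $\Y$ be its $m$-th root stack along all the $D_i^\pm$. Then $-K_\Y=-K_\Z+\frac1m\sum(D_i^++D_i^-)$ is ample for large $m$. The only fixed component outside these divisors is $\{u_i=v_i=0\}=\X$. We take $p=\pm\sum(D_i^+-D_i^-)$.
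\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
(1) This is case (i). In a weighted projective space, a reductive extension of $G$ acts on the homogeneous ideal of $V$, so the equations can be chosen to span an invariant space. The map on $N^1$ is onto by the Lefschetz theorem if $\dim V\ge3$, and trivially if $\dim V=1$.

(2) Let $\X$ be the $n$-th root stack of a Fano manifold $Z_0$ along $B$, with $n\geq2$. Put $\LL=B+K_{Z_0}$. The CY condition gives $B=n\LL$ and $-K_{Z_0}=(n-1)\LL$. So $\X=[V/\mu_n]$, where the cyclic cover $V$ is a smooth divisor in the total space of $\LL$.

Let $Z$ be the square root stack of $\PP(\OO\oplus\LL)$ along the section at infinity. The zero section $D_0$ is nef and relatively ample, so $-K_Z=(n-\frac32)\LL+\frac32D_0$ is ample. Now apply case (ii), noting that $N^1(\X)=N^1(Z_0)$.

(3) A product of master spaces is a master space, with $p=p_1+p_2$. Passing to an \'etale cover replaces $G$ by a subgroup. Apply this to the master spaces from (2) for $\Sigma$ and $E$, and to the diagonal $\mathbb Z_2$. Finally, $N^1(\Sigma\times E)=N^1(\Sigma)\oplus N^1(E)$.
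\end{proof}

\section{Localization on the master space}

\subsection{Notation}

Let $\Y$ be a master space, with fixed locus $\F$ and normal bundle $N$. After replacing $\T$ by a finite cover, it acts trivially on $\F$ and with integer weights on $N$. Let $\lambda$ be the equivariant parameter. On each sector of $\F$, the bundle $N$ splits by weight and by age. We attach to each Chern root $\nu$ its weight $w\ne0$ and its age $\alpha\in[0,1)$.

Choose a basis $p_1,\dots,p_k$ of $N^1(\Y)$ consisting of sufficiently divisible ample classes. Put $Q^\beta=\prod Q_i^{p_i\cdot\beta}$ and
\[
\K=\C[[\lambda-1,Q_1,\dots,Q_k]].
\]
For a divisor class $\xi$, let $\partial_\xi Q^\beta=(\xi\cdot\beta)Q^\beta$. Rational functions of $z$ are expanded at $z=0$, separately for each monomial in $Q$.

Restriction identifies the equivariant Chen--Ruan cohomology of $\Y$, tensored with $\K$, with $H_\F:=H^*_{\rm CR}(\F)\otimes\K$. We write $(\ ,\ )$ for its pairing and $\pi$ for the projection onto the summand $H\otimes\K$.

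Let $\Omega^\Y$ be the equivariant GW classes of $\Y$. The coefficient of $Q^\beta$ in $\Omega^\Y_{g,n}$ is polynomial in $\lambda$, and its degree is a constant minus $c_1(\Y)\cdot\beta$. Since $\Y$ is Fano,
\begin{equation}\label{poly}
\text{every $\Omega^\Y_{g,n}$ has coefficients in }\C[\lambda^{\pm1},Q].
\end{equation}
Define $M^\Y$ by
\[
(M^\Y\gamma,\phi)=(\gamma,\phi)+\sum_\beta Q^\beta\Big\langle\gamma,\frac\phi{z-\psi}\Big\rangle_{0,2,\beta}.
\]
It is unitary. For an equivariant divisor class $\xi$, it satisfies
\begin{equation}\label{qde}
M^\Y\circ(z\partial_\xi+\xi\star)=(z\partial_\xi+\xi)\circ M^\Y .
\end{equation}

\subsection{Factorization of the GW classes}

Consider the GW theory of $\F$ twisted by the inverse equivariant Euler class of $R\Gamma(C,f^*N)$. Let $\bt(z)\in H_\F[[z]]$ vanish at $Q=0$. Insert $\bt(\psi)$, with descendant $\psi$, at any number of extra unordered markings. Let $\omega_{g,n}$ be the resulting classes on $\Mb_{g,n}$, and let $\langle\cdots\rangle_\bt$ be the resulting genus zero correlators. Define $M^\F$ from them in the same way as $M^\Y$, and put $\mathsf S(z)=M^\F(z)^*$. All these objects are direct sums over the components of $\F$.

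We need two standard consequences of the splitting axiom \cite{KM,Giv}. First, $\psi_1+\psi_2$ is the divisor of genus zero curves with a node separating the two markings. This gives
\begin{equation}\label{two}
\Big\langle\frac\phi{z-\psi},\frac{\phi'}{z'-\psi}\Big\rangle_\bt=\frac{(\mathsf S(z)\phi,\mathsf S(z')\phi')-(\phi,\phi')}{z+z'},
\end{equation}
and likewise for $\Y$. Second, $\psi_i-{\rm st}^*\psi_i$ is the divisor on which the $i$-th marking lies on a contracted tree. Hence a descendant insertion $\mathbf x(\psi)$ may be replaced in $\omega_{g,n}$ by the ancestor insertion $[\mathsf S\mathbf x]_+(\psi)$, where $[\ ]_+$ keeps the non-negative powers of $z$.

Expanding \eqref{two} in $1/z'$ gives
\begin{equation}\label{one}
(\mathbf x(-z),\phi)+\Big\langle\mathbf x(\psi),\frac\phi{z-\psi}\Big\rangle_\bt=\big([\mathsf S\mathbf x]_+(-z),\mathsf S(z)\phi\big).
\end{equation}

\begin{prop}\label{loc}
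There are a series $\bt$ and a unitary $R\in\End(H_\F)[[z]]$, with $R|_{Q=0}=1$, such that
\[
M^\Y=M^\F R,\qquad\Omega^\Y=R^\bullet\omega .
\]
The coefficients of $\bt$ are algebraic cycle classes, supported on sectors with trivial monodromy in $G$.
\end{prop}

\begin{proof}
We apply virtual localization \cite{GP}. Call a component of a fixed stable map \emph{moving} if it is not mapped into $\F$. Such a component is rational, and its special points lie among its two fixed points. The connected components of the union of the other components are the \emph{vertices}.

At a node between a vertex and a moving component, the smoothing parameter has non-zero weight. The localization contribution therefore splits there, with the factor $1/(-\psi-\psi')$. We do not need to describe the moduli of chains of moving components.

Let $\langle\cdots\rangle'$ be the contribution to a genus zero series of $\Y$ from the fixed loci on which each marking carrying a fraction lies on a moving component. Define power series $\bt,\mathbf a,\mathbf b$ by
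\begin{gather*}
(\bt(z),\phi)=\Big\langle\frac{\phi}{-z-\psi}\Big\rangle',\qquad
(\mathbf a(z)\gamma,\phi)=(\gamma,\phi)+\Big\langle\gamma,\frac{\phi}{-z-\psi}\Big\rangle',\\
(\mathbf b(z,z'),\phi\otimes\phi')=\Big\langle\frac{\phi}{-z-\psi},\frac{\phi'}{-z'-\psi}\Big\rangle'.
\end{gather*}
Thus the unmarked trees attached to a vertex add up to the insertion $\bt(\psi)$. The trees with one marking $\gamma$, including the empty tree, add up to $\mathbf a(\psi)\gamma$. The unmarked trees attached to vertices at two points add up to $\mathbf b(\psi,\psi')$. A $G$-cover of a genus zero twisted curve with one marking has trivial monodromy at that marking. This proves the last assertion.

In the two-point series defining $M^\Y$, the descendant marking lies either on a moving component or on a vertex. These cases give the two terms on the left of \eqref{one}, with $\mathbf x=\mathbf a\gamma$. Hence $M^\Y=M^\F R$ with $R(z)=[\mathsf S\mathbf a]_+(-z)$. This operator is unitary because $M^\Y$ and $M^\F$ are.

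Next take the two-point series of $\Y$ with descendants at both markings. The loci on which both markings lie on one vertex contribute \eqref{two}. On the other loci, cut at the outer ends of the first and last moving components between the markings, and apply \eqref{one} at each end. These loci contribute
\[
\big(\mathsf e(-z,-z'),\mathsf S(z)\phi\otimes\mathsf S(z')\phi'\big),\qquad \mathsf e:=[(\mathsf S\otimes\mathsf S)\mathbf b]_+ .
\]
Comparing with \eqref{two} for $\Y$, we get $\mathsf e=\mathsf e_R$.

Finally, for stable $(g,n)$, group the fixed loci by the stable graph formed by those vertices which ${\rm st}$ does not contract entirely. The rest of the curve consists of trees of the three kinds above. After passing to ancestors, the vertices carry $\omega$, the legs carry $[\mathsf S\mathbf a]_+(\psi)=R(-\psi)$, and the edges carry $\mathsf e_R$. This is the sum $R^\bullet\omega$.
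\end{proof}

\subsection{The shift operator}

For manifolds, the next formula is Iritani's intertwining theorem \cite[Section 3]{Ir1}. We follow his proof and keep track of the ages.

\begin{prop}\label{shift}
There is an operator $\mathbb S=B\,e^{-z\partial_\lambda}$, where $B$ has entries in $\C[\lambda^{\pm1},Q^{\pm1}][[z]]$, with the following property. The operator $\mathcal S=M^\Y\,\mathbb S\,(M^\Y)^{-1}$ commutes with $\pi$, and on each sector of $\X$ it is
\begin{equation}\label{S}
\mathcal S=\prod_{(\nu,w,\alpha)}\frac{\prod_{c\le0}(\nu+w\lambda+(c-\alpha)z)}{\prod_{c\le-w}(\nu+w\lambda+(c-\alpha)z)}\;e^{-z\partial_\lambda},\qquad c\in\mathbb Z .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal E\to\PP^1$ be the $\Y$-bundle associated with $\OO(-1)$. It carries an action of $\T\times\C^*$ with parameters $\lambda,z$. The action on the fibres over $0$ and $\infty$ is through $\lambda$ and $\lambda+z$ respectively.

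Consider the genus zero invariants of $\mathcal E$ in section classes $\sigma$, with one insertion pushed forward from each of these fibres. Weight them by $Q^{\sigma-\sigma_\X}$, where $\sigma_\X$ is the class of a constant section through $\X$. They define a map between the equivariant Chen--Ruan cohomologies of the two fibres. Let $\mathbb S$ be this map, followed by the identification of the fibres, which sends $\lambda$ to $\lambda-z$.

The invariants are polynomial in $\lambda,z$. Every effective section class is the class of a constant section plus an effective class of $\Y$. As in \eqref{poly}, only finitely many classes contribute. This gives the form of $B$.

A fixed stable map consists of a constant section through $\F$, with trees in the two fibres. The trees add up to $M^\Y(\lambda,z)$ and $M^\Y(\lambda+z,-z)$. By unitarity, $\mathcal S$ is the contribution of the section itself, so it preserves each component of $\F$.

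The section is an orbifold line with inverse monodromies at $0$ and $\infty$, and it is parametrized by a sector of $\F$. The automorphism factors are the same as for the trivial bundle $\Y\times\PP^1$, and they produce the orbifold pairing. A root $(\nu,w,\alpha)$ gives a line bundle of degree $-w$ on the section. In a coordinate $x$ on $\PP^1$, its monomial sections are $x^{\alpha+i}$, $i\in\mathbb Z$, of weight $\nu+w\lambda-(\alpha+i)z$. They are regular at $0$ for $i\ge0$, and at $\infty$ for $\alpha+i\le-w$.

By the \v Cech complex, the inverse Euler class of the cohomology of this bundle becomes, after $\lambda\mapsto\lambda-z$, the factor displayed in \eqref{S}. For $\alpha=0$ there is a further factor $1/(\nu+w\lambda)$, which belongs to the pairing $(\ ,\ )$.
\end{proof}

\section{From polynomiality to quasi-modularity}

We now prove Theorem \ref{criterion}. Grade $H((z))$ by $\deg(\phi z^k)=\deg\phi+k$, using the Chen--Ruan degree \emph{of $\X$}. All elements of $\K$ have degree zero. The grading operator is $\Gr=z\partial_z+\deg$.

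An operator is \emph{filtered} if all its homogeneous components have degree $\ge0$, and \emph{positive} if they all have degree $>0$. The \emph{leading part} of a filtered operator is its component of degree zero.

Fix a logarithm of each weight $w$. From now on we identify the $\X$-summand of $H_\F$ with $H\otimes\K$ by restriction followed by multiplication by
\[
C=\prod_{\alpha=0}(\nu+w\lambda)^{-1/2}\prod_{\alpha>0}(w\lambda)^{\alpha-1/2}.
\]
The operator $C$ is filtered, its entries are algebraic, and it turns $(\ ,\ )$ into $\eta$.

\subsection{The leading part of the fixed locus theory}

\begin{lem}\label{lead}
There are $u\in\K$, $\kappa\in\K^\times$ and $t\in\mathfrak t\otimes\K$ such that, with $\tau=\sum p_i|_\X\log Q_i+t$, the following hold on $H\otimes\K$.
\begin{itemize}
\item[(a)] For homogeneous insertions, $\omega_{g,n}$ equals $\kappa^{2g-2+n}\Omega_{g,n}(\tau)$ plus classes of higher degree.
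\item[(b)] $M^\F=e^{u/z}M'$, where $M'$ and its inverse are filtered. The leading part $M_0$ of $M'$ satisfies $M_0^{-1}(z\partial_\xi+\xi|_\X)M_0=z\partial_\xi+(\partial_\xi\tau)\star$ for $\xi\in N^1(\Y)$.
\end{itemize}
The twisted part of $t$ vanishes at $Q=0$. It vanishes identically if $V$ has no sector of age one.
\end{lem}

\begin{proof}
By Proposition \ref{loc}, $\pi\bt$ is supported on sectors that come from $V$. These have integral age, since $K_V$ is trivial. So the only component of $\pi\bt$ of degree less than one is a multiple of $\one$.

Define $\bt'$ by $\bt'-z\one=[e^{u/z}(\pi\bt-z\one)]_+$. There is a unique $u$, vanishing at $Q=0$, for which $\bt'$ has no component of degree zero. By the string equation, replacing $\pi\bt$ by $\bt'$ leaves $\omega$ unchanged and multiplies $M^\F$ by $e^{-u/z}$. The component of $\bt'$ of degree one has the form $t'+\epsilon z\one$ with $t'\in\mathfrak t\otimes\K$.

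By orbifold Riemann--Roch, the twisting class is the constant
\[
\prod_{\text{roots}}(w\lambda)^{g-1-\nu\cdot\beta+\sum_i\alpha_i}
\]
plus classes of positive degree. Here $\alpha_i$ is the age at the $i$-th marking. Since $c_1(\X)=0$, the virtual dimension does not depend on $\beta$. So the terms of lowest degree come from this constant and from $t'+\epsilon z\one$.

The factors $(w\lambda)^{-\nu\cdot\beta}$ shift $\tau$ by a divisor class. At the extra markings, the factors $(w\lambda)^{\alpha_i}$ rescale the twisted part of $t'$. The remaining factors combine with $C^{-1}$ at the $n$ markings to give $\prod(w\lambda)^{(2g-2+n)/2}$. The dilaton equation removes $\epsilon z\one$, divides $t'$ by $1-\epsilon$, and contributes $(1-\epsilon)^{2-2g-n}$. The divisor equation now gives (a), with $\kappa=(1-\epsilon)^{-1}\prod(w\lambda)^{1/2}$.

The same count for two-point invariants shows that $M'$ is filtered and that $M'-1$ strictly raises degrees in $H$. It also gives $\prod Q_i^{p_i/z}\cdot M_0=\mathsf M(\tau,z)$. This proves (b).
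\end{proof}

\subsection{The summand is algebraic}

Call a matrix over $\K[[z]]$ \emph{of finite type} if all its coefficients lie in one finitely generated algebra of algebraic power series.

\begin{lem}\label{split}
There is a unitary $\Theta\in\End(H_\F)[[z]]$ of finite type, with $\Theta|_{Q=0}=1$, such that $R\Theta^{-1}$ commutes with $\pi$.
\end{lem}

\begin{proof}
Put $\Pi=R^{-1}\pi R=(M^\Y)^{-1}\pi M^\Y=\sum_{i\ge0}\Pi_iz^i$. By \eqref{qde},
\[
z\partial_p\Pi+[p\star,\Pi]=0,\qquad \Pi^2=\Pi .
\]
The matrix $p\star$ is algebraic by \eqref{poly}. At $Q=0$, $\lambda=1$, it is nilpotent on $H$ and invertible on the complementary summand. Hensel's lemma factors its characteristic polynomial accordingly, and gives an algebraic spectral projector. This projector commutes with $\Pi_0$ and agrees with it at $Q=0$, so the two are equal.

Decompose matrices into blocks with respect to $\Pi_0$. The operator ${\rm ad}(p\star)$ is invertible on the off-diagonal blocks. So the first equation determines the off-diagonal blocks of $\Pi_i$ from $\Pi_{i-1}$. The second determines its diagonal blocks from $\Pi_0,\dots,\Pi_{i-1}$. Only $\partial_p$ and one fixed inverse are used, so $\Pi$ is of finite type.

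Now use Kato's formula \cite[I.4.6]{Kato}:
\[
\Theta=\big(\pi\Pi+(1-\pi)(1-\Pi)\big)\big(1-(\Pi-\pi)^2\big)^{-1/2}.
\]
It satisfies $\Theta\Pi=\pi\Theta$, and it is unitary because $\Pi(-z)^*=\Pi(z)$. The constant term $\Xi$ of the square root is algebraic by the implicit function theorem. Its higher terms are found by inverting the fixed operator $X\mapsto\Xi X+X\Xi$. So $\Theta$ is of finite type.
\end{proof}

\subsection{The filtration is algebraic}

Let $\widetilde R$ be the restriction of $R\Theta^{-1}$ to $H\otimes\K[[z]]$.

\begin{lem}\label{grading}
There is a $\K$-linear operator $\mathcal G=\Gr+\mathcal N$, with $\mathcal N$ a positive matrix over $\K((z))$, such that the matrix $\widetilde R^{-1}\mathcal G\widetilde R-z\partial_z$ has algebraic coefficients.
\end{lem}

\begin{proof}
An operator on $H_\F((z))$ that commutes with $\Pi$ induces operators on $H\otimes\K((z))$ in three ways: we may conjugate it by $\Theta$, by $R$, or by $M'R$. We call these the \emph{algebraic}, \emph{middle} and \emph{flat} frames. The first two differ by $\widetilde R$. The last two differ by the filtered operator $M'$.

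Conjugation by a filtered matrix with filtered inverse preserves the form ``$\Gr$ plus positive''. We may therefore check this form in the flat frame, and we may ignore $C$ there.

The operator $\mathbb S$ commutes with $\Pi$. In the flat frame it is $e^{-u/z}\mathcal Se^{u/z}$, which is \eqref{S} multiplied by a unit of $\K[[z]]$. For each root, the signed number of factors in \eqref{S} is $w$. So there are $\mu\in\K^\times$ and $c\in\K$, independent of the sector, such that
\begin{equation}\label{expand}
\mu^{-1}\mathbb S=1-z\partial_\lambda+\lambda^{-1}\big(c_1(N)-\age(N)\,z\big)+cz+(\text{degree}\ge2)
\end{equation}
in the flat frame. Here $c_1(N)$ is the non-equivariant class.

In the middle frame, $\mathbb S$ has no negative powers of $z$, because $R$ and $B$ have none. It has no negative powers of $Q$, because it has none in the flat frame. By \eqref{expand}, $\mu^{-1}\mathbb S-1$ is positive there, hence nilpotent modulo $z$. The same is then true of the nilpotency in the algebraic frame, where $\mathbb S$ has algebraic coefficients by Proposition \ref{shift}. So $\mu$, the only eigenvalue of $\mathbb S|_{z=0}$, is algebraic. Moreover the series
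\[
\mathcal D=-z^{-1}\log(\mu^{-1}\mathbb S)
\]
converges $z$-adically, and it has algebraic coefficients in the algebraic frame. Since $\mathbb S$ is semilinear for $\lambda\mapsto\lambda-z$, the operator $\mathcal D$ is $\partial_\lambda$ plus a matrix. In the flat frame, \eqref{expand} gives
\begin{equation}\label{D}
\lambda\mathcal D=\lambda\partial_\lambda-c_1(N)/z+\age(N)-\lambda c+(\text{positive}).
\end{equation}

Next let $\xi$ be the equivariant class $c_1(\Y)$, and let $\deg_\Y$ be the Chen--Ruan degree of $\Y$ on $H_\F$. By the dimension formula, the Euler operator $\mathsf E=z\partial_z+\lambda\partial_\lambda+\partial_\xi+\deg_\Y$ commutes with $M^\Y$. By \eqref{qde}, the operator $\mathsf E'=\mathsf E-\partial_\xi-z^{-1}\xi\star$ then commutes with $\Pi$. It has algebraic coefficients in the algebraic frame.

On $\X$ we have $\deg_\Y=\deg+\age(N)$. Also $\xi|_\X=c_1(N)+\text{scalar}$, because $c_1(\X)=0$. So in the flat frame
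\[
\mathsf E'=\Gr+\lambda\partial_\lambda+\age(N)-c_1(N)/z+\text{scalar}/z .
\]
Subtracting \eqref{D}, we obtain
\[
\mathsf E'-\lambda\mathcal D=\Gr+c_{-1}/z+c_0+(\text{positive}),\qquad c_{-1},c_0\in\K .
\]
This operator is $\K$-linear, and it has the same form in the middle frame.

The trace of a positive matrix is $O(z)$, and so is the trace of $\widetilde R^{-1}z\partial_z\widetilde R$. Hence $c_{-1}$ and $c_0$ can be read off from the trace of the matrix part in the algebraic frame, and they are algebraic. We take $\mathcal G=\mathsf E'-\lambda\mathcal D-c_{-1}/z-c_0$ in the middle frame.
\end{proof}

\begin{lem}\label{birk}
We have $\widetilde R=\widehat U\,W$, where both factors are unitary and equal to $1$ at $Q=0$, the factor $\widehat U\in\End(H)\otimes\K[[z]]$ is filtered, and $W$ is of finite type.
\end{lem}

\begin{proof}
The algebra $\End(H)[[z]]$ is the direct sum of the subalgebra of filtered elements and the span $\mathfrak n$ of the elements of negative degree. The subalgebra $\mathfrak n$ is finite-dimensional and nilpotent. Induction on the order in $Q$ gives a unique factorization $\widetilde R=\widehat UW$ with $\widehat U$ filtered, $W\in1+\mathfrak n\otimes\K$, and both equal to $1$ at $Q=0$. Both subalgebras are stable under $X(z)\mapsto X(-z)^*$. By uniqueness, both factors are unitary.

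Put $\mathcal G'=\widetilde R^{-1}\mathcal G\widetilde R$. Then $W\mathcal G'W^{-1}=\widehat U^{-1}\mathcal G\widehat U$, so
\begin{equation}\label{system}
W\mathcal G'W^{-1}-\Gr\quad\text{is positive}.
\end{equation}
By Lemma \ref{grading}, this is a system of polynomial equations for the finitely many entries of $W$, with coefficients algebraic over $\C(\lambda,Q)$.

The system has at most one solution in $1+\mathfrak n$ over any field extension. Indeed, the quotient $X$ of two solutions satisfies $[\Gr,X]=X\mathcal N_1-\mathcal N_2X$ with $\mathcal N_1,\mathcal N_2$ positive. Suppose that the lowest component $X_e$ of $X$ has degree $e<0$. The component of degree $e$ of this equation is $eX_e=0$, which is a contradiction. So $X=1$.

The scheme defined by \eqref{system} thus has dimension zero, and the entries of $W$ are algebraic.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

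Extend $W$ by the identity on the other summands of $H_\F$. By Proposition \ref{loc} and \eqref{compose},
\[
\big((W\Theta)^{-1}\big)^\bullet\,\Omega^\Y=\big(R\Theta^{-1}W^{-1}\big)^\bullet\omega .
\]
By \eqref{poly} and Lemmas \ref{split} and \ref{birk}, the left side has coefficients in one finitely generated algebra $\OO'$ of algebraic series, for all $g$ and $n$. The right side is a direct sum, and its $\X$-summand is $\widehat U^\bullet\omega$.

Let $U\in\mathsf B(\K)$ be the leading part of $\widehat U$. In the graph sum, the legs do not lower degrees. The edge term $\mathsf e_{\widehat U}$ has degree at least $\delta-1$, and its part of that degree is $\mathsf e_U$. By Lemma \ref{lead}(a), the component of $(\widehat U^\bullet\omega)_{g,n}(\phi)$ of degree $\delta(g-1)+\sum\deg\phi_i$ is therefore
\[
\kappa^{2g-2+n}\,(U^\bullet\Omega(\tau))_{g,n}(\phi).
\]
So this class has coefficients in $\OO'$. For $(g,n)=(0,3)$ and $\phi_1=\one$ it equals $\kappa\chi(U)\,\eta(\phi_2,\phi_3)$. Hence $\kappa\chi(U)\in\OO'$. After inverting this unit, we obtain condition (b) of Definition \ref{qm} over $\OO'$.

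For an equivariant divisor class $\xi$, conjugate $z\partial_\xi+\xi\star$ by $W\Theta$. The result has coefficients in $\OO'$. By \eqref{qde}, its restriction to the $\X$-summand is
\[
\text{scalar}+\widehat U^{-1}M'^{-1}(z\partial_\xi+\xi|_\X)M'\widehat U ,
\]
where $\xi|_\X$ is the non-equivariant restriction. By Lemma \ref{lead}(b), the component of degree one is $U^{-1}(z\partial_\xi+(\partial_\xi\tau)\star)U$. This is condition (a) over $\OO'$.

It remains to cut down the parameters. Let $\rho$ be the rank of $N^1(\Y)\to N^1(\X)$. Choose positive integers $m_{ia}$ such that the classes $\ell_a=\sum_im_{ia}p_i$, $1\le a\le\rho$, have independent restrictions to $\X$. Substitute
\[
\lambda=1,\qquad Q_i=\prod_ay_a^{m_{ia}} .
\]
This turns $\partial_{\ell_a}$ into $\theta_a$, and it turns $\tau$ into a chart of dimension $\rho$. It maps $\OO'$ onto a finitely generated algebra $\OO\subset\C[[y]]$ of algebraic series. Conditions (a) and (b) are preserved. The assertion on the twisted part is the last statement of Lemma \ref{lead}. \qed

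\end{document}
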